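\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theoremINTRO}{Theorem}
\newtheorem{propositionINTRO}[theoremINTRO]{Proposition}
\newtheorem{corollaryINTRO}[theoremINTRO]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definitionINTRO}[theoremINTRO]{Definition}
\newtheorem{remarkINTRO}[theoremINTRO]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\wh}{\widehat}

\title{Sublevel sets of functions with a positive mixed derivative:
counter-examples in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
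\maketitle

\begin{abstract}
Carbery, Christ and Wright proved that the functions $u$ with
$\pt_1\cdots\pt_du\ge1$ on $[0,1]^d$ obey a uniform estimate
$|\{|u|\le\eps\}|\le C\eps^\gamma$ for some $\gamma>0$. Their work left open
whether $\gamma$ can be taken arbitrarily close to the natural value $1/d$, as
is the case for $d\le2$. We show that the answer is negative for every $d\ge3$.
In dimension three we construct polynomials with $\pt_1\pt_2\pt_3u\ge1$ whose
sublevel sets have measure at least $\eps^{3/10+o(1)}$. More generally, under
the hypothesis $\pt^\beta u\ge1$ the exponent $1/|\beta|$ fails by a power as
soon as three entries of $\beta$ are equal to one.
\end{abstract}

\section{Introduction}

A function of one variable with $u^{(k)}\ge1$ satisfies $|u|\le\eps$ on a set of
length at most $C_k\eps^{1/k}$. This is the sublevel set form of van der
Corput's lemma. Its strength is its uniformity: nothing is assumed about the
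other derivatives of $u$. In several variables the analogous hypothesis is
\begin{equation}\label{hyp}
\pt^\beta u\ge1\quad\text{in }[0,1]^d,
\end{equation}
where $\beta\neq0$ is a multi-index, and the expected bound is
$\eps^{1/|\beta|}$, possibly up to logarithms. However, \eqref{hyp} now leaves a
lot of freedom. For $\beta=(1,1,1)$ we may add to $u$ any function of two
variables, and also any function with a non-negative mixed derivative, however
large. We prove that this freedom is enough to defeat the expected bound.

\subsection{Definitions and context}

For $u:[0,1]^d\to\R$ and $\eps>0$ we set
$E_\eps(u):=\{x\in[0,1]^d:|u(x)|\le\eps\}$.

\begin{definitionINTRO}
A number $\gamma\ge0$ is \emph{admissible} for $\beta$ if there is a constant
$C$ such that $|E_\eps(u)|\le C\eps^\gamma$ for all $\eps>0$ and all smooth $u$
satisfying~\eqref{hyp}. We denote by $\gamma(\beta)$ the supremum of the
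admissible numbers. When $\beta=(1,\dots,1)$ has $d$ entries we write $\gamma_d$
for $\gamma(\beta)$.
\end{definitionINTRO}

Carbery, Christ and Wright~\cite{CCW} proved that $\gamma(\beta)>0$ for every
$\beta$. On the other hand, the sublevel sets of
$(x_1+\dots+x_d-d/2)^{|\beta|}$ are slabs of width comparable to
$\eps^{1/|\beta|}$, so that $\gamma(\beta)\le1/|\beta|$. The following problem
goes back to their paper (see also the survey~\cite{CW}):
\begin{equation}\label{question}
\text{``Is it always true that $\gamma(\beta)=1/|\beta|$?''}
\end{equation}

Several results point to a positive answer. The exponent $1/|\beta|$ holds in
every dimension for polynomials, with a constant depending on the degree
\cite[Theorem~7.1]{CCW}. Further estimates for functions of bounded complexity
are due to Phong, Stein and Sturm~\cite{PSS} and to Gressman~\cite{Gr}. Without
such a restriction, $\gamma_2=1/2$ by~\cite{CCW}, and Chen, Silier and
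Zhang~\cite{CSZ} have recently obtained $\gamma(\beta)=1/|\beta|$ for
$\beta=(2,2)$, $(2,3)$ and $(3,3)$. In dimension three the argument
of~\cite{CCW}, which we now recall, gives $1/4\le\gamma_3\le1/3$.

\begin{remarkINTRO}\label{rem:CS}
Let $\pt_1\cdots\pt_du\ge1$ and let $E^t$ be the section of $E_\eps(u)$ at
$x_d=t$. For $s\ne t$, the function $v:=(u(\cdot,t)-u(\cdot,s))/(t-s)$ satisfies
$\pt_1\cdots\pt_{d-1}v\ge1$, and $|v|\le2\eps/|t-s|$ on $E^s\cap E^t$. If
$\gamma<1$ is admissible in dimension $d-1$, the Cauchy--Schwarz inequality
yields
\[
|E_\eps(u)|^2\le\int_0^1\!\!\int_0^1|E^s\cap E^t|\,ds\,dt\le C\eps^\gamma .
\]
Since $\gamma_1=1$, it follows that $\gamma_d\ge2^{1-d}$.
\end{remarkINTRO}

For $\beta=(1,\dots,1)$ the problem has a combinatorial side: an axis-parallel
box with all its corners in $E_\eps(u)$ has volume at most $2^d\eps$. Sets
without large boxes, and their discrete analogues, are studied
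in~\cite{CCW,Katz,Kel,KKM}, and recently by Kova\v{c}~\cite{Ko} in the plane and
by Menezes~\cite{Me} in dimension three. The absence of large boxes is only a
necessary condition for lying in a sublevel set. A negative answer to
Question~\eqref{question} requires the construction of the function itself.

\subsection{The answer to Question~\eqref{question}}

We begin with a simple example, built from the single equation
\begin{equation}\label{model:intro}
\sum_{p}b_p-\sum_{p<q}a_pa_q=\text{constant}.
\end{equation}
Here $a_p$ is the integer formed by the first $n$ binary digits of $x_p$, and
$b_p$ is the integer formed by the next $2n$ digits.

\begin{propositionINTRO}[Proposition~\ref{prop:model}]\label{model:introprop}
For $d\ge3$ we have $\gamma_d\le 2/(3d-3)$.
\end{propositionINTRO}

This is smaller than $1/d$ for $d\ge4$, but in dimension three it only matches
the slab. Our main result covers this last dimension.

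\begin{theoremINTRO}[Theorem~\ref{thm:main}]\label{main:intro}
Let $d\ge3$. For every small enough $\eps>0$ there is a polynomial $u$ with
$\pt_1\cdots\pt_du\ge1$ in $[0,1]^d$ and
\begin{equation}\label{main:ineq}
|E_\eps(u)|\ \ge\ \eps^{\frac{3}{4d-2}}\,
\exp\Big(-C\big(\log\tfrac1\eps\big)^{2/3}\log\log\tfrac1\eps\Big),
\end{equation}
where $C$ depends only on $d$.
\end{theoremINTRO}

Since $3/(4d-2)<1/d$ for $d\ge3$, the theorem and Remark~\ref{rem:CS} determine
the dimensions in which the natural exponent is correct.

\begin{corollaryINTRO}
We have $\gamma_d=1/d$ if and only if $d\le2$. Moreover
$1/4\le\gamma_3\le3/10$.
\end{corollaryINTRO}

Let us describe the proof. We expand $x_1\cdots x_d$ in products of binary digits
and keep the terms of size at least $2^{-M}$. This is the hyperbolic cross
truncation familiar from Smolyak's sparse grids~\cite{Sm}. The resulting function
$P$ is within $2^{-M+o(M)}$ of $x_1\cdots x_d$, and its mixed derivative is a
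signed measure carried by a sparse grid. Suppose that a function $\Psi$ vanishes
on a set $E$, and that its mixed derivative is a non-negative measure charging
every point of this grid. We call $\Psi$ a barrier. For $\Lambda$ large, the
function
\[
u=x_1\cdots x_d-P+\Lambda\Psi
\]
then has mixed derivative at least one, and it is small on $E$. The size of
$\Lambda$ plays no role, so barriers can be built in many successive stages
without any bookkeeping of constants.

We build them from two-dimensional sections. An equation such
as~\eqref{model:intro} is paid for only once in the measure of $E$, but it
constrains all the pairs of variables simultaneously. The planar sections
of~\eqref{model:intro} are versions of Elekes' extremal configuration for the
Szemer\'edi--Trotter theorem~\cite{El}, and planar barriers are related to the
matrices without positive cycles of Pach and Tardos~\cite{PT}.

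Two more ingredients are needed in dimension three. First, we replace
\eqref{model:intro} by many short equations, and we let the free digits alternate
with the digits which are solved for. This imitates the subring examples of
incidence geometry in positive characteristic. Second, we break the symmetry:
the third variable receives three times fewer free digits than the first two.

\subsection{Derivatives of higher order}

The sets that we construct come in families which fill a fixed proportion of the
cube. Thanks to this, the gain persists when further variables are added,
whatever their orders of differentiation.

\begin{theoremINTRO}[Theorem~\ref{thm:beta}]\label{beta:intro}
If $d\ge3$ of the entries of a multi-index $\beta$ are equal to one, then
\[
\gamma(\beta)\le\Big(|\beta|+\frac{d-2}{3}\Big)^{-1}<\frac1{|\beta|}.
\]
\end{theoremINTRO}

\subsection{Further questions}

We do not determine the exact value of $\gamma_3$, and we have not tried to
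optimize the exponents for large $d$. Our examples say nothing about
Question~\eqref{question} for derivatives of higher order in the plane. Finally,
we have no useful upper bound on their mixed derivatives. We do not know whether
the exponent $1/3$ holds under the two-sided condition
$1\le\pt_1\pt_2\pt_3u\le2$.

\subsection{Conventions and notation}

For an integer $m\ge1$ we write $[m]:=\{1,\dots,m\}$. Tuples of integers are
ordered coordinate by coordinate, and $|\sigma|$ is the sum of the entries of
$\sigma$. A set $R\subset[L]^d$ is a \emph{down-set} if it contains every
$\sigma'\in[L]^d$ which lies below one of its elements.

Given an integer $L\ge1$, we set $N:=2^L$, $G:=\{0,\dots,N-1\}$ and
$V:=\{1,\dots,N-1\}$. The binary digits $e_\sigma(X)\in\{0,1\}$ of $X\in G$ are
defined by $X/N=\sum_{\sigma=1}^Le_\sigma(X)2^{-\sigma}$. We refer to
$\sigma\in[L]$ as a \emph{position}. For an interval $J$ of positions, the
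integer written in these positions is
\[
X^J:=\sum_{\sigma\in J}2^{\max J-\sigma}e_\sigma(X).
\]
The \emph{level} $\ell(v)$ of $v\in V$ is the position of its last non-zero digit.
For $v\in V^d$ we put $\ell(v):=(\ell(v_1),\dots,\ell(v_d))$. A function on $G^d$
has \emph{depth} $\sigma\in[L]^d$ if, for each $p$, it depends on $X_p$ only
through its first $\sigma_p$ digits.

The \emph{mixed difference} of $U:G^d\to\R$ is
\[
\Delta U(v):=\sum_{\eta\in\{0,1\}^d}(-1)^{|\eta|}U(v-\eta),\qquad v\in V^d .
\]
With $A\subset G^d$ we associate the compact set
\[
\wh A:=\bigcup_{X\in A}N^{-1}\big(X+[0,1/2]^d\big)\subset[0,1]^d,
\qquad |\wh A|=(2N)^{-d}\,\#A .
\]
The constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $d$, or on
$\beta$ in Section~\ref{S:beta}.

\subsection{Outline of the paper}

In Section~\ref{S:barriers} we introduce barriers and prove
Proposition~\ref{model:introprop}. Section~\ref{S:main} contains the proof of
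Theorem~\ref{main:intro}, and Section~\ref{S:beta} that of
Theorem~\ref{beta:intro}. The proofs use no result from the literature beyond
polynomial approximation of smooth functions.

\section{Barriers and a first counter-example}\label{S:barriers}

Subtracting one from $v\in V$ turns its last non-zero digit into $0$ and all the
later digits into $1$. Hence, in one variable,
\begin{equation}\label{digit}
\Delta e_\sigma(v)=
\begin{cases}
0&\text{if }\sigma<\ell(v),\\
1&\text{if }\sigma=\ell(v),\\
-1&\text{if }\sigma>\ell(v).
\end{cases}
\end{equation}
We record three facts for repeated use.
\begin{itemize}
\item[(D1)] The mixed difference of a product $\prod_pf_p(X_p)$ is
$\prod_p\Delta f_p(v_p)$. If $U$ does not depend on one of the variables, then
$\Delta U=0$.
\item[(D2)] If $U$ has depth $\sigma$, then $\Delta U(v)=0$ unless
$\ell(v)\le\sigma$. Indeed, if $\ell(v_p)>\sigma_p$, then $v_p$ and $v_p-1$ share
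their first $\sigma_p$ digits.
\item[(D3)] The function $X\mapsto X^J$ has difference $1$ at every $v$ with
$\ell(v)\in J$. This follows from~\eqref{digit} and
$2^m-(2^{m-1}+\dots+1)=1$.
\end{itemize}

\begin{definition}
Let $A\subset G^d$ and $R\subset[L]^d$. A \emph{barrier} for $(A,R)$ is a function
$\Psi:G^d\to\R$ such that
\[
\Psi=0\ \text{ on }A,\qquad
\Delta\Psi(v)>0\ \text{ if }\ell(v)\in R,\qquad
\Delta\Psi(v)=0\ \text{ if }\ell(v)\notin R.
\]
\end{definition}

The zero function is a barrier for $(A,\emptyset)$. We first explain how barriers
produce sublevel sets.

\begin{proposition}\label{prop:smooth}
Let $1\le M\le L$. Assume that $(A,R)$ has a barrier and that $R$ contains every
$\sigma\in[L]^d$ with $|\sigma|\le M$. Then there is $u\in C^\infty(\R^d)$ such
that
\[
\pt_1\cdots\pt_du\ge1\ \text{ in }\R^d
\qquad\text{and}\qquad
|u|\lesssim M^{d-1}2^{-M}\ \text{ on }\wh A .
\]
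\end{proposition}

\begin{proof}
\textit{Step 1.} Let $\Psi$ be the barrier and let
\[
P(X):=\sum_{\sigma\in[L]^d,\ |\sigma|\le M}2^{-|\sigma|}
\prod_{p=1}^de_{\sigma_p}(X_p).
\]
By (D2), $\Delta P(v)$ vanishes unless $|\ell(v)|\le M$, and in that case
$\Delta\Psi(v)>0$. Since $V^d$ is finite, there is $\Lambda>0$ such that
$U:=\Lambda\Psi-P$ satisfies $\Delta U\ge0$. Moreover $U=-P$ on $A$.

\medskip
\textit{Step 2.} Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on
$(-\infty,-1/2]$ and $\chi=1$ on $[0,\infty)$. For $f:G\to\R$, the function
\[
\mathcal If(x):=f(0)+\sum_{v\in V}\Delta f(v)\,\chi(Nx-v)
\]
is smooth and equals $f(X)$ on $N^{-1}(X+[0,1/2])$. Let $\widetilde U$ be obtained
by applying $\mathcal I$ to $U$ in each variable. Then $\widetilde U=U(X)$ on
$N^{-1}(X+[0,1/2]^d)$, and
\[
\pt_1\cdots\pt_d\widetilde U(x)
=\sum_{v\in V^d}\Delta U(v)\prod_{p=1}^dN\chi'(Nx_p-v_p)\ge0 .
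\]
Thus $u(x):=x_1\cdots x_d+\widetilde U(x)$ satisfies $\pt_1\cdots\pt_du\ge1$.

\medskip
\textit{Step 3.} Let $X\in A$ and $x\in N^{-1}(X+[0,1/2]^d)$. Each $x_p$ has a
binary expansion which begins with the $L$ digits of $X_p$. Multiply these $d$
expansions. As $M\le L$, the terms with $|\sigma|\le M$ add up to $P(X)$.
Therefore
\[
0\le u(x)=x_1\cdots x_d-P(X)\le\sum_{m>M}m^{d-1}2^{-m}
\lesssim M^{d-1}2^{-M}.\qedhere
\]
\end{proof}

The next lemma collects three ways to obtain new barriers.

\begin{lemma}\label{lem:rules}
Let $A\subset G^d$.
\begin{itemize}
\item[(i)] If $(A,R)$ and $(A,R')$ have barriers, then so does $(A,R\cup R')$.
\item[(ii)] Assume that $(A,R)$ has a barrier and that $R\subset R'$. Let $\Phi$
vanish on $A$, with $\Delta\Phi(v)>0$ for $\ell(v)\in R'\sm R$ and
$\Delta\Phi(v)=0$ for $\ell(v)\notin R'$. Then $(A,R')$ has a barrier.
\item[(iii)] Let $d\ge3$, $p<q$ and $R\subset[L]^2$. For $Z\in G^{d-2}$, let
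$A_Z\subset G^2$ be the section of $A$ obtained by giving the values $Z$ to the
variables other than $X_p,X_q$. If every $(A_Z,R)$ has a barrier, then so does
$(A,\{\sigma\in[L]^d:(\sigma_p,\sigma_q)\in R\})$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), add the two barriers. For (ii), take $\Phi+\Lambda\Psi$, where $\Psi$ is
a barrier for $(A,R)$ and $\Lambda$ is large.

For (iii) we may assume that $(p,q)=(1,2)$. Let $\Psi_Z$ be a barrier for
$(A_Z,R)$ and put $\Psi(X_1,X_2,Z):=\Lambda^{|Z|}\Psi_Z(X_1,X_2)$. This function
vanishes on $A$. For $v\in V^2$ and $z\in V^{d-2}$,
\[
\Delta\Psi(v,z)=\Lambda^{|z|}\sum_{\eta\in\{0,1\}^{d-2}}
(-\Lambda)^{-|\eta|}\,\Delta\Psi_{z-\eta}(v).
\]
If $\ell(v)\notin R$, every term is zero. If $\ell(v)\in R$, the sum tends to
$\Delta\Psi_z(v)>0$ as $\Lambda\to\infty$. There are finitely many pairs $(v,z)$,
so a large $\Lambda$ works for all of them.
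\end{proof}

We now show that, in two variables, a barrier extends across a block of digits
which is determined by the earlier digits and by the other variable.

\begin{lemma}\label{lem:word}
Let $A\subset G^2$ and let $D\subset[L]^2$ be a down-set such that $(A,D)$ has a
barrier. Let $J=\{w+1,\dots,w'\}$ with $1\le w<w'\le L$. Assume that
\[
X^J=f(X)+g(Y)+\sum_\nu h_\nu(X,Y)\qquad\text{for }(X,Y)\in A,
\]
where $f$ has depth $w$, $g$ is arbitrary, and each of the finitely many
functions $h_\nu$ has a depth $(\sigma_\nu,\tau_\nu)\in D$ with
$\sigma_\nu\le w$. If $(w,\tau)\in D$, then $(A,D\cup([w']\times[\tau]))$ has a
barrier. The same statement holds with the two variables exchanged.
\end{lemma}

\begin{proof}
Let $D':=D\cup([w']\times[\tau])$. Since $[w]\times[\tau]\subset D$, we have
$D'\sm D\subset J\times[\tau]$. The function
\[
\Phi(X,Y):=\Big(X^J-f(X)-g(Y)-\sum_\nu h_\nu(X,Y)\Big)\,Y^{[\tau]}
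\]
vanishes on $A$. We expand it and examine each term.

The product $g(Y)Y^{[\tau]}$ does not depend on $X$. The product $f(X)Y^{[\tau]}$
has depth $(w,\tau)\in D$. The product $h_\nu Y^{[\tau]}$ has depth
$(\sigma_\nu,\max(\tau_\nu,\tau))$, which either equals $(\sigma_\nu,\tau_\nu)$ or
lies below $(w,\tau)$, and so belongs to $D$. By (D1) and (D2), none of these
terms contributes to $\Delta\Phi(v)$ when $\ell(v)\notin D$.

The remaining term $X^JY^{[\tau]}$ has depth $(w',\tau)$. By (D1) and (D3), its
mixed difference is $1$ when $\ell(v)\in J\times[\tau]$. We conclude with
Lemma~\ref{lem:rules}~(ii).
\end{proof}

These tools suffice for the example~\eqref{model:intro}, which shows the method
in its simplest form.

\begin{proposition}[Proposition~\ref{model:introprop}]\label{prop:model}
For $d\ge3$ we have $\gamma_d\le2/(3d-3)$.
\end{proposition}

\begin{proof}
Let $n\ge1$ and $L=M=3(d-1)n$. Put $J:=\{n+1,\dots,3n\}$, $a(X):=X^{[n]}$ and
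$b(X):=X^J$. The integer-valued function
\[
\sum_pb(X_p)-\sum_{p<q}a(X_p)a(X_q)
\]
takes at most $d^24^n$ values. Hence one of its level sets $A$ satisfies
$|\wh A|\gtrsim4^{-n}$. Every two-dimensional section $A_Z$ of $A$ is given by an
equation
\[
b(X)+b(Y)=a(X)a(Y)+\kappa\,a(X)+\kappa\,a(Y)+\kappa',
\]
with constants $\kappa,\kappa'$ depending on $Z$. By (D1)--(D3), the right-hand
side minus the left-hand side is a barrier for $(A_Z,[n]^2)$.
Lemma~\ref{lem:word} with $\tau=n$ gives a barrier for $(A_Z,[3n]\times[n])$. The
same lemma, with the variables exchanged and $\tau=3n$, then gives one for
$(A_Z,[3n]^2)$.

By Lemma~\ref{lem:rules}~(iii) and (i), there is a barrier for $(A,R)$, where $R$
is the set of $\sigma$ with at least two entries in $[3n]$. If $\sigma\notin R$,
then $|\sigma|>3(d-1)n=M$. Proposition~\ref{prop:smooth} thus provides $u$ with
$\pt_1\cdots\pt_du\ge1$ and $|u|\lesssim n^{d-1}2^{-3(d-1)n}$ on a set of measure
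$\gtrsim2^{-2n}$. It remains to let $n\to\infty$.
\end{proof}

\section{Counter-examples in every dimension $d\ge3$}\label{S:main}

Throughout this section we fix $d\ge3$ and an integer $n\ge3$, and we set
\begin{equation}\label{param}
K:=3n^2,\qquad T:=Kn=3n^3,\qquad L:=(4d-2)n^3,\qquad M:=L-5dn^2-1 .
\end{equation}
We will impose $K$ equations, each of which costs roughly a factor $2^{-n}$ in
density.

\subsection{The digits and the equations}

Let $m_1=m_2:=3n$ and $m_p:=n$ for $3\le p\le d$. For the variable $X_p$ we cut the
first
\[
L_p:=m_p(n^2-n)+3n^3\le L
\]
positions into consecutive intervals, in the order
\[
F_1,\ B_1,\ F_2,\ B_2,\ \dots,\ F_{m_p},\ B_{m_p},\ B_{m_p+1},\ \dots,\ B_{3n}.
\]
Each $F_l$ has length $n^2-n$ and each $B_l$ has length $n^2$. For $p=1,2$ the
list ends with $B_{m_p}$. The positions in the intervals $F_l$ are called
\emph{free}. We cut $B_l$ further into $n$ consecutive intervals of length $n$,
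denoted by $J^p_k$ for $(l-1)n<k\le ln$. This defines $J^p_1,\dots,J^p_K$.

Next we give each $\sigma\in[L_p]$ a \emph{rank} $r_p(\sigma)$. The positions of
$F_l$ receive, in increasing order, the ranks
\[
(l-1)n^2+1,\ \dots,\ ln^2-n .
\]
A position which is not free receives the rank of the last free position before
it. Thus $r_p$ is non-decreasing, injective on the free positions, and constant
on each $J^p_k$. Observe that $n$ ranks are skipped between $F_l$ and $F_{l+1}$.
This gap is what will keep the construction of the barrier from being circular.

\begin{lemma}\label{lem:rank}
For each $p$ the following properties hold.
\begin{itemize}
\item[(i)] A free position of rank at most $kn$ comes before $J^p_k$.
\item[(ii)] If $\sigma\in J^p_k$ and $\sigma'>\sigma$ is free, then
$r_p(\sigma)\ge(k-1)n$ and $r_p(\sigma')>r_p(\sigma)+n$.
\item[(iii)] Every $\sigma\in[L_p]$ satisfies $1\le r_p(\sigma)\le m_pn^2$ and
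$\sigma\ge2r_p(\sigma)-5n^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J^p_k\subset B_l$, so that $k\le ln$. A free position of rank at most
$kn\le ln^2$ lies in some $F_{l'}$ with $l'\le l$. This gives (i). In the
situation of (ii) we have $l<m_p$. Hence $r_p(\sigma)=ln^2-n\ge(k-1)n$, while
$r_p(\sigma')\ge ln^2+1$.

For (iii), let $F_l$ be the last free interval which starts at or before
$\sigma$. Then $r_p(\sigma)\le ln^2$ with $l\le m_p\le3n$, and
$\sigma>(l-1)(2n^2-n)\ge2ln^2-5n^2$.
\end{proof}

Let $p<q$. For $\alpha=(\alpha_1,\alpha_2)\in[L_p]\times[L_q]$ we write
$r(\alpha):=r_p(\alpha_1)+r_q(\alpha_2)$, and we say that $\alpha$ is free if both
of its entries are free. We introduce the down-set
\[
R^{pq}:=\{\alpha\in[L_p]\times[L_q]:r(\alpha)\le T\}
\]
and we divide its free elements into the bands
\[
\Gamma^{pq}_k:=\{\alpha\text{ free}:(k-1)n<r(\alpha)\le kn\},\qquad k\in[K].
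\]
To each band we attach a bilinear form in the digits,
\[
S^{pq}_k(X,Y):=\sum_{\substack{\alpha,\alpha'\in\Gamma^{pq}_k\\ \alpha'\le\alpha}}
2^{\,r(\alpha)-r(\alpha')}\,e_{\alpha'_1}(X)\,e_{\alpha'_2}(Y).
\]

\begin{lemma}\label{lem:band}
The function $S^{pq}_k$ takes integer values between $0$ and $T^42^n$. Moreover,
$\Delta S^{pq}_k(v)\ge1$ whenever $\ell(v)\in\Gamma^{pq}_k$.
\end{lemma}

\begin{proof}
Each variable has at most $T$ free positions, so the sum has at most $T^4$ terms.
In each of them $0\le r(\alpha)-r(\alpha')<n$. This proves the first assertion.

Let now $\lambda:=\ell(v)\in\Gamma^{pq}_k$. By~\eqref{digit}, only the terms with
$\lambda\le\alpha'\le\alpha$ contribute to $\Delta S^{pq}_k(v)$. Fix
$\alpha\in\Gamma^{pq}_k$ with $\alpha\ge\lambda$. As $r$ is non-decreasing, every
free $\alpha'$ between $\lambda$ and $\alpha$ belongs to $\Gamma^{pq}_k$. The sum
over $\alpha'$ therefore splits into a product of two factors, one for each
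variable. With $m:=r_p(\alpha_1)-r_p(\lambda_1)$, the first factor is
\[
2^m-\sum_{\substack{\lambda_1<\sigma\le\alpha_1\\ \sigma\text{ free}}}
2^{\,r_p(\alpha_1)-r_p(\sigma)}\ \ge\ 2^m-\sum_{i=0}^{m-1}2^i=1,
\]
because distinct free positions have distinct ranks. The second factor is at
least $1$ for the same reason. Since $\alpha=\lambda$ is one of the possible
choices, the lemma follows.
\end{proof}

For $X\in G^d$ and $k\in[K]$ we now define
\[
H_k(X):=\sum_{p=1}^dX_p^{J^p_k}-\sum_{p<q}S^{pq}_k(X_p,X_q).
\]
By Lemma~\ref{lem:band}, $H_k$ takes at most $d^2T^42^n$ values. Hence
$H:=(H_1,\dots,H_K)$ takes at most
\begin{equation}\label{Q}
Q_n:=\big(d^2T^42^n\big)^K=2^{\,3n^3+O(n^2\log n)}
\end{equation}
values. Our examples come from the level sets of $H$.

\subsection{Barriers for the sections}

\begin{proposition}\label{prop:section}
Let $A$ be a level set of $H$, let $p<q$, and let $A_Z\subset G^2$ be a section of
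$A$ in the variables $(X,Y)=(X_p,X_q)$. Then $(A_Z,R^{pq})$ has a barrier.
\end{proposition}

\begin{proof}
We drop the superscript $pq$. Once the other variables are frozen, the equations
of $A_Z$ read
\begin{equation}\label{section}
X^{J^p_k}+Y^{J^q_k}=S_k(X,Y)+f_k(X)+g_k(Y),\qquad k\in[K].
\end{equation}
Up to a constant, $f_k$ is the sum of the forms of index $k$ which couple $X$ with
a frozen variable. It involves only free digits of rank at most $kn$. By
Lemma~\ref{lem:rank}~(i), these come before $J^p_k$. The same is true of the
digits of $X$ which appear in $S_k$. Likewise, the digits of $Y$ which appear in
$g_k$ or in $S_k$ come before $J^q_k$.

By Lemma~\ref{lem:rules}~(i), there is a largest down-set $D\subset R$ such that
$(A_Z,D)$ has a barrier. Let $k\in\{0,\dots,K\}$ be the largest integer such that
$\Gamma_j\subset D$ for all $1\le j\le k$. We have to show that $D=R$.

\medskip
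\textit{Step 1. If $(\sigma,\tau)$ is a minimal element of $R\sm D$, then
$\sigma\notin J^p_j$ and $\tau\notin J^q_j$ for all $j\le k$.}

Suppose that $\sigma\in J^p_j=\{w+1,\dots,w'\}$ with $j\le k$. We have $w\ge1$, and
$(w,\tau)\in D$ by minimality. Write the $j$-th equation in~\eqref{section} as
\[
X^{J^p_j}=f_j(X)+\big(g_j(Y)-Y^{J^q_j}\big)+S_j(X,Y).
\]
The function $f_j$ has depth $w$. Each monomial of $S_j$ has a depth in
$\Gamma_j\subset D$ whose first entry is at most $w$. Lemma~\ref{lem:word}
therefore gives a barrier for the down-set $D\cup([w']\times[\tau])$. This set is
contained in $R$, because $r_p(w')=r_p(\sigma)$. It also contains
$(\sigma,\tau)$, which contradicts the choice of $D$. The argument for $\tau$ is
the same.

\medskip
\textit{Step 2. We have $k=K$.}

Suppose that $k<K$, and let $\overline\Gamma\subset R$ be the down-set generated
by $\Gamma_{k+1}$. We claim that
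\begin{equation}\label{claim}
\overline\Gamma\sm\Gamma_{k+1}\subset D .
\end{equation}
Let $\alpha\in\overline\Gamma\sm\Gamma_{k+1}$. We first note that
$r(\alpha)\le kn$. This is clear if $\alpha$ is free. Otherwise, choose
$\alpha'\in\Gamma_{k+1}$ above $\alpha$. Lemma~\ref{lem:rank}~(ii), applied to an
entry of $\alpha$ which is not free, gives $r(\alpha)<r(\alpha')-n\le kn$.

Assume that $\alpha\notin D$, and let $(\sigma,\tau)\le\alpha$ be a minimal
element of $R\sm D$. Then $r_p(\sigma)+r_q(\tau)\le kn$. The pair $(\sigma,\tau)$
is not free, since it would then lie in
$\Gamma_1\cup\dots\cup\Gamma_k\subset D$. Say that $\sigma\in J^p_j$, the other
case being identical. As $(\sigma,\tau)\in\overline\Gamma$, there is a free
position after $\sigma$. By Lemma~\ref{lem:rank}~(ii),
\[
(j-1)n\le r_p(\sigma)<kn .
\]
Thus $j\le k$, which is excluded by Step~1. This proves~\eqref{claim}.

Let $\Phi$ be the right-hand side minus the left-hand side of the $(k+1)$-th
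equation in~\eqref{section}. It vanishes on $A_Z$, and
$\Delta\Phi=\Delta S_{k+1}$ by (D1). By (D2), this mixed difference is zero when
$\ell(v)\notin\overline\Gamma$. By~\eqref{claim} and Lemma~\ref{lem:band}, it is
positive when $\ell(v)\in\overline\Gamma\sm D$. Lemma~\ref{lem:rules}~(ii) gives a
barrier for $(A_Z,D\cup\overline\Gamma)$. Hence $\Gamma_{k+1}\subset D$, contrary
to the choice of $k$.

\medskip
\textit{Step 3.} Since $k=K$, Step~1 shows that a minimal element of $R\sm D$ must
be free. But the free elements of $R$ lie in
$\Gamma_1\cup\dots\cup\Gamma_K\subset D$. Therefore $D=R$.
\end{proof}

\subsection{Covering the sparse grid}

The unequal choice of the numbers $m_p$ is made for the sake of the next lemma.

\begin{lemma}\label{lem:cover}
If $\sigma\in[L]^d$ and $|\sigma|\le M$, then $(\sigma_p,\sigma_q)\in R^{pq}$ for
some $p<q$.
\end{lemma}

\begin{proof}
Assume that $(\sigma_p,\sigma_q)\notin R^{pq}$ for all $p<q$. We show that
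$|\sigma|\ge(4d-2)n^3-5dn^2$, which is larger than $M$ by~\eqref{param}.

Let $I:=\{1,2\}\cup\{p\ge3:\sigma_p\le L_p\}$. For $p\in I$, put
$\rho_p:=r_p(\sigma_p)$ if $\sigma_p\le L_p$, and $\rho_p:=T$ otherwise. The second
case occurs only for $p\in\{1,2\}$, and then $\sigma_p>L_p=2T-3n^2$. For
$p\notin I$ we have $\sigma_p>L_p=4n^3-n^2$. Together with
Lemma~\ref{lem:rank}~(iii), this gives
\begin{equation}\label{sum}
|\sigma|\ \ge\ 2\sum_{p\in I}\rho_p+4(d-\#I)\,n^3-5dn^2 .
\end{equation}
Moreover,
\begin{equation}\label{pairs}
\rho_p+\rho_q>T=3n^3\qquad\text{for distinct }p,q\in I.
\end{equation}
If $\sigma_p\le L_p$ and $\sigma_q\le L_q$, this is our assumption. Otherwise, one
of the two terms equals $T$ and the other is at least $1$.

For $p\in I$ with $p\ge3$ we have $\rho_p\le n^3$. By~\eqref{pairs} there is at
most one such index. If there is none, then~\eqref{sum} and~\eqref{pairs} yield
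\[
|\sigma|+5dn^2\ge6n^3+4(d-2)n^3=(4d-2)n^3 .
\]
If there is one, say $p$, then $\rho_1$ and $\rho_2$ both exceed $3n^3-\rho_p$.
Thus $\rho_1+\rho_2+\rho_p\ge6n^3-\rho_p\ge5n^3$, and
\[
|\sigma|+5dn^2\ge10n^3+4(d-3)n^3=(4d-2)n^3 .\qedhere
\]
\end{proof}

We gather the outcome of the construction in a form that will also serve in
Section~\ref{S:beta}.

\begin{proposition}\label{prop:partition}
There is $\eps_n=2^{-(4d-2)n^3+O(n^2)}$ with the following property. The grid
$G^d$ can be partitioned into sets $A_1,\dots,A_{Q_n}$, some of which may be
empty, for which there are functions $u_j\in C^\infty(\R^d)$ with
\[
\pt_1\cdots\pt_du_j\ge1\ \text{ in }\R^d
\qquad\text{and}\qquad
|u_j|\le\eps_n\ \text{ on }\wh{A_j}.
\]
\end{proposition}

\begin{proof}
Take the level sets of $H$, and complete the list with empty sets, for which we
put $u_j:=x_1\cdots x_d$. Let $A$ be a level set. By
Proposition~\ref{prop:section} and Lemma~\ref{lem:rules}~(iii) and (i), there is
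a barrier for $(A,R)$, where
\[
R:=\bigcup_{p<q}\{\sigma\in[L]^d:(\sigma_p,\sigma_q)\in R^{pq}\}.
\]
By Lemma~\ref{lem:cover} we may apply Proposition~\ref{prop:smooth}. It gives the
conclusion with $\eps_n=CM^{d-1}2^{-M}$.
\end{proof}

\begin{theorem}[Theorem~\ref{main:intro}]\label{thm:main}
Let $d\ge3$. For every small enough $\eps>0$ there is a polynomial $u$ with
$\pt_1\cdots\pt_du\ge1$ in $[0,1]^d$ which satisfies~\eqref{main:ineq}. In
particular $\gamma_d\le3/(4d-2)$.
\end{theorem}

\begin{proof}
Let $n\ge3$ be the least integer with $\eps_n\le\eps/2$. For small $\eps$ we also
have $\eps_{n-1}>\eps/2$, so that
\[
\log_2(1/\eps)=(4d-2)n^3+O(n^2).
\]
Let $A_j$ be the largest of the sets in Proposition~\ref{prop:partition}.
By~\eqref{Q},
\[
|\wh{A_j}|\ge2^{-d}Q_n^{-1}\ge\eps^{\frac3{4d-2}}\exp(-Cn^2\log n).
\]
Since $n\lesssim(\log(1/\eps))^{1/3}$, this bound has the form required
in~\eqref{main:ineq}. Finally, let $u$ be a polynomial close enough to
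$\frac32u_j$ in $C^d([0,1]^d)$. Then $\pt_1\cdots\pt_du\ge1$ in the cube and
$|u|\le\eps$ on $\wh{A_j}$.
\end{proof}

\section{Derivatives of higher order}\label{S:beta}

We use the additional variables to run through the sets of the partition in
Proposition~\ref{prop:partition}.

\begin{theorem}[Theorem~\ref{beta:intro}]\label{thm:beta}
If $d\ge3$ of the entries of $\beta$ are equal to one, then
$\gamma(\beta)\le(|\beta|+(d-2)/3)^{-1}$.
\end{theorem}

\begin{proof}
We write the variables as $(x,y)\in[0,1]^d\times[0,1]^{d'}$, so that
$\pt^\beta=\pt_{x_1}\cdots\pt_{x_d}\pt_y^{\beta'}$, and we let $m:=|\beta'|$. If
$m=0$, we use Theorem~\ref{thm:main} with functions independent of $y$. Assume
from now on that $m\ge1$.

Let $A_j$, $u_j$ and $\eps_n$ be given by Proposition~\ref{prop:partition}. Choose
disjoint closed intervals $I_1,\dots,I_{Q_n}\subset[1/2,1]$ of length $1/(4Q_n)$.
Choose smooth functions $\theta_j\ge0$ on $\R$ with $\sum_j\theta_j=1$ and
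$\theta_j=1$ on $I_j$. The sets $\wh{A_j}$ are compact and disjoint, so there is
$c\in C^\infty(\R^d)$ which maps each $\wh{A_j}$ into $I_j$. Define
\[
W(x,s):=\int_{c(x)}^s\frac{(s-t)^{m-1}}{(m-1)!}\sum_j\theta_j(t)\,u_j(x)\,dt .
\]
This function is smooth, and $\pt_s^mW=\sum_j\theta_j(s)u_j(x)$. Consequently
\[
\pt_{x_1}\cdots\pt_{x_d}\pt_s^mW\ge1\ \text{ everywhere},
\qquad
|W|\le\eps_nQ_n^{-m}\ \text{ on each }\wh{A_j}\times I_j .
\]

Now put
\[
s(y):=y_1+\frac{y_2+\dots+y_{d'}}{2d'},
\qquad
u(x,y):=(2d')^m\,W(x,s(y)).
\]
Every partial derivative of $s$ is a constant which is at least $1/(2d')$, so
$\pt^\beta u\ge1$. For fixed $y_2,\dots,y_{d'}$, the range of $s$ contains
$[1/2,1]$. Hence $\{y:s(y)\in I_j\}$ has measure $1/(4Q_n)$. As
$\sum_j|\wh{A_j}|=2^{-d}$, we obtain $|u|\lesssim\eps_nQ_n^{-m}$ on a set of
measure $2^{-d-2}Q_n^{-1}$.

By~\eqref{Q} and Proposition~\ref{prop:partition},
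$\eps_n=Q_n^{-(4d-2)/3+o(1)}$ as $n\to\infty$. Every admissible $\gamma$ therefore
satisfies $\gamma\,(m+(4d-2)/3)\le1$. Since
$m+(4d-2)/3=|\beta|+(d-2)/3$, the theorem is proved.
\end{proof}

\begin{thebibliography}{CCW99}

\bibitem[CCW99]{CCW}
A.~Carbery, M.~Christ and J.~Wright.
Multidimensional van der Corput and sublevel set estimates.
\emph{J. Amer. Math. Soc.}, 12(4):981--1015, 1999.

\bibitem[CSZ26]{CSZ}
Y.~Chen, O.~Silier and R.~Zhang.
Cartesian grids and planar sublevel sets for mixed derivatives.
arXiv:2612.39624, 2026.

\bibitem[CW02]{CW}
A.~Carbery and J.~Wright.
What is van der Corput's lemma in higher dimensions?
\emph{Publ. Mat.}, Extra:13--26, 2002.

\bibitem[Ele02]{El}
Gy.~Elekes.
Sums versus products in number theory, algebra and Erd\H{o}s geometry.
In \emph{Paul Erd\H{o}s and his Mathematics II}, Bolyai Soc. Math. Stud. 11, 2002.

\bibitem[Gre11]{Gr}
P.~T.~Gressman.
Uniform geometric estimates of sublevel sets.
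\emph{J. Anal. Math.}, 115:251--272, 2011.

\bibitem[Kat99]{Katz}
N.~H.~Katz.
On the self crossing six sided figure problem.
\emph{New York J. Math.}, 5:121--130, 1999.

\bibitem[Kel00]{Kel}
T.~Keleti.
Density and covering properties of intervals of $\R^n$.
\emph{Mathematika}, 47:229--242, 2000.

\bibitem[KKM02]{KKM}
N.~H.~Katz, E.~Krop and M.~Maggioni.
Remarks on the box problem.
\emph{Math. Res. Lett.}, 9(4):515--519, 2002.

\bibitem[Kov26]{Ko}
V.~Kova\v{c}.
Nontrivial bounds for Carbery's rectangle problem.
Hexagon preprint 2611.01444v1, 2026.

\bibitem[Men26]{Me}
D.~Menezes.
The three-dimensional Erd\H{o}s box problem has exponent $11/4$.
arXiv:2609.22381, 2026.

\bibitem[PSS01]{PSS}
D.~H.~Phong, E.~M.~Stein and J.~Sturm.
Multilinear level set operators, oscillatory integral operators, and Newton
polyhedra.
\emph{Math. Ann.}, 319(3):573--596, 2001.

\bibitem[PT06]{PT}
J.~Pach and G.~Tardos.
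Forbidden paths and cycles in ordered graphs and matrices.
\emph{Israel J. Math.}, 155:359--380, 2006.

\bibitem[Smo63]{Sm}
S.~A.~Smolyak.
Quadrature and interpolation formulas for tensor products of certain classes of
functions.
\emph{Soviet Math. Dokl.}, 4:240--243, 1963.

\end{thebibliography}

\end{document}
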